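\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\setminus}{\smallsetminus}
\renewcommand{\emptyset}{\varnothing}
\renewcommand\AA{\mathbb{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cO{\mathcal{O}}
\newcommand\cF{\mathcal{F}}
\newcommand\cX{\mathscr{X}}
\newcommand\rH{\mathrm{H}}
\newcommand\bw{\mathbf{w}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\epsi}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Aut}{Aut}
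\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\DefqG}{Def^{\mathrm{qG}}}
\newcommand{\modspace}[2]{\mathrm{M}^\mathrm{Kps}_{#1, #2}}

\title[On the topology of K-moduli of Fano $3$-folds]{On the topology of K-moduli of Fano $3$-folds: \\ every fundamental group occurs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the topology of K-moduli spaces of Fano varieties obeys a form of Murphy's law, already in dimension $3$ and on the K-stable locus.
First, every finitely presented group is the fundamental group of a connected component of the K-moduli space of Fano $3$-folds, and every finite connected simplicial complex is a retract of such a component.
Second, every singularity defined by squarefree quadratic monomials occurs on the reduced K-moduli space, and every finitely presented group is the fundamental group of a link.
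Both results follow from the explicit determination of a large class of connected components by toric deformation theory.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we ask how complicated a K-moduli space of Fano varieties can be as a topological space. We write $\modspace{n}{V}$ for the projective scheme which parametrises K-polystable Fano $n$-folds of anticanonical volume $V$.

Kaloghiros and Petracci \cite{KP} discovered that $\modspace{3}{V}$ can be locally reducible and can be non-reduced. Petracci then found embedded points \cite{Pet_embedded} and points with arbitrarily many branches \cite{Pet_toric}. Recently, Petracci and Villa \cite{PV} found non-reduced points which are K-stable. These results suggest that some universality theorem, in the spirit of Vakil's Murphy's law \cite{Vakil}, should hold. On the other hand, Petracci \cite{Pet_toric} proved that Vakil's law fails for deformation spaces of isolated $\QQ$-Gorenstein toric singularities, which are the source of the obstructions in these examples.

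We prove that toric singularities nevertheless produce universal topology, both globally and locally.

\subsection{Fundamental groups and singularities of K-moduli}

Our first result concerns entire connected components.

\begin{theorem}\label{thm:global}
Let $\Delta$ be a finite connected simplicial complex and let $n \geq 3$. There exist $V \in \QQ_{>0}$, a connected component $C$ of $\modspace{n}{V}$ and an embedding $|\Delta| \hookrightarrow C$ such that:
\begin{enumerate}
\item $|\Delta|$ is a retract of $C$;
\item $\pi_1(|\Delta|) \to \pi_1(C)$ is an isomorphism;
\item if $n=3$, every point of $C$ corresponds to a K-stable Fano $3$-fold.
\end{enumerate}
In particular, every finitely presented group is the fundamental group of a connected component of the K-moduli space of Fano $3$-folds.
\end{theorem}

By (1), the integral cohomology of $\Delta$ is a direct summand of that of $C$, so that arbitrary torsion occurs. We do not know of an earlier example of a component of K-moduli of Fano varieties which is not simply connected.

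The second result is the local counterpart. It refines the unboundedness of the number of branches, since the way in which the branches meet can now be prescribed.

\begin{theorem}\label{thm:local}
Let $n \geq 3$.
\begin{enumerate}
\item If $J \subset \CC[t_1, \dots, t_r]$ is generated by squarefree quadratic monomials, then $\Spec \CC[t_1, \dots, t_r]/J$ is isomorphic to an open subscheme of $(\modspace{n}{V})_{\mathrm{red}}$ for some $V$.
\item Every finitely presented group is the fundamental group of the link of a point of $\modspace{n}{V}$ for some $V$.
\end{enumerate}
If $n=3$, all the points involved can be taken to be K-stable.
\end{theorem}

\begin{remark}
The bound $n \geq 3$ is sharp. The spaces $\modspace{2}{V}$ are normal \cite[Proposition~2.3]{KP}. Hence they are unibranch, and the first Betti number of each of their components is even.
\end{remark}

\subsection{Explicit connected components}

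A \emph{pair variety} is a reduced closed subscheme $Y \subseteq (\PP^1)^r$ which is defined, as a set, by finitely many equalities of unordered pairs
\begin{equation}\label{eq:pairs}
\{a,b\} = \{c,d\}.
\end{equation}
Here each of $a,b,c,d$ is either one of the coordinates $x_1, \dots, x_r$ or one of the constants $0,1,\infty$. A pair variety is a union of products of projective lines, and is usually reducible. Theorems~\ref{thm:global} and~\ref{thm:local} are deduced from:

\begin{theorem}\label{thm:main}
Let $Y$ be a non-empty pair variety and let $n \geq 3$. There exist $V \in \QQ_{>0}$ and an open and closed subscheme $C \subseteq \modspace{n}{V}$ with $C_{\mathrm{red}} \simeq Y$. If $n=3$, every point of $C$ corresponds to a K-stable Fano $3$-fold whose automorphism group has order $3$.
\end{theorem}

The proof is organised as follows. In \S\ref{sec:family}, we attach Fano $3$-folds with a $2$-torus action to the Minkowski decompositions of a lattice polygon $Q$, with the summands placed at points of $\PP^1$. We obtain a family which is versal at every point of a \emph{projective} base. This is what gives access to whole connected components. Minkowski decompositions are governed by only two linear equations, but the unknowns are bounded integers, so two equations with large coefficients can encode any linear system. In \S\ref{sec:quotients}, we use this to design a polygon from $Y$, and we remove the torus action by dividing by an automorphism of order $3$. In \S\ref{sec:topology}, we study the topology of pair varieties.

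The family of \S\ref{sec:family} compactifies Altmann's versal deformation \cite{Altmann}. Deformations of varieties with a torus action of complexity one were studied through Minkowski decompositions by Ilten and Vollmert \cite{IV}, and our stability computation is of the kind introduced by Ilten and S\"u\ss{} \cite{IS}. For del Pezzo surfaces, components of K-moduli which parametrise points on $\PP^1$ appear in \cite{Pet_curve, LP}. Passing to a finite quotient to gain K-stability was suggested, but not carried out, in \cite[\S1]{PV}. That singular varieties and their links can have arbitrary fundamental groups is known from the work of Simpson \cite{Simpson} and of Kapovich and Koll\'ar \cite{KK}.

\begin{remark}
We prescribe the reduced structure of $C$ and not its nilpotents (see Remark~\ref{rmk:nilpotents}), so we make no claim about Vakil's law in its scheme-theoretic form. The singularities of our $3$-folds become worse as $Y$ becomes more complicated. This cannot be avoided, since $\epsi$-log canonical Fano $3$-folds are bounded for each $\epsi>0$ \cite{Birkar}.
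\end{remark}

\subsection{Notation and conventions}
We work over $\CC$, and topological statements refer to the analytic topology. A \emph{Fano variety} is a projective variety with klt singularities and ample anticanonical divisor. We set $\zeta = e^{2\pi i/3}$, and $\mu_k$ is the group of $k$th roots of unity. The divisor of a point $q \in \PP^1$ is written $[q]$.

Throughout, $N$ is the rank $2$ lattice $\ZZ[\zeta] \subset \CC$, its dual is $M$, and $T = \Spec \CC[M]$. The character associated to $u \in M$ is $\chi^u$, and the transpose of $\gamma \in \GL(N)$ is $\gamma^*$.

\section{Preliminaries}

Here we state the known results on which our proofs depend.

\subsection{$\QQ$-Gorenstein deformations and K-moduli}

A flat projective family of Fano varieties is \emph{$\QQ$-Gorenstein} if the reflexive powers of its relative canonical sheaf are flat and commute with base change. Such families of Fano $3$-folds form an algebraic stack $\cF$, locally of finite type over $\CC$ \cite[\S4]{BHLLX}.

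Infinitesimal $\QQ$-Gorenstein deformations of $X$ correspond to deformations of its canonical cover stack \cite{AH}. The tangent space of their functor $\DefqG X$ fits in an exact sequence (see \cite[\S2.1]{KP})
\begin{equation}\label{eq:localglobal}
0 \longrightarrow \rH^1(X, T_X) \longrightarrow \mathbb{T}^{\mathrm{qG},1}_X \longrightarrow \rH^0(X, \mathscr{T}^{\mathrm{qG},1}_X).
\end{equation}
The sheaf $\mathscr{T}^{\mathrm{qG},1}_X$ vanishes where the canonical cover is smooth. Where $X$ is Gorenstein, it is the usual sheaf of first order deformations.

We refer to \cite{Xu_book} for the construction and the projectivity of $\modspace{n}{V}$.

\begin{lemma}\label{lem:etale}
Let $\cX \to S$ be a $\QQ$-Gorenstein family of K-polystable Fano $n$-folds of volume $V$ over a scheme of finite type. Suppose that it is miniversal at a closed point $s$, and that every automorphism of $\cX_s$ extends to an automorphism of $\cX$ over $S$. Then $S \to \modspace{n}{V}$ is \'etale at $s$.
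\end{lemma}

\begin{proof}
By the slice theorem \cite{AHR} (see \cite[\S2.2]{KP}), the reductive group $\Aut(\cX_s)$ acts on the hull $\widehat{\cO}_{S,s}$, and the ring of invariants is the completed local ring of $\modspace{n}{V}$. By hypothesis the action on the tangent space is trivial. By reductivity the action on the hull is trivial too.
\end{proof}

\subsection{K-stability}

For a divisorial valuation $v$ over a Fano variety $X$, set $\beta(v) = A_X(v) - S(v)$. Here $A_X(v)$ is the log discrepancy. The number $S(v)$ is the limit, for $k$ large and divisible, of the average of $v/k$ on a basis of $\rH^0(X,-kK_X)$ compatible with the filtration given by $v$ \cite{BJ}.

\begin{theorem}[{\cite{Fujita, LWX, Zhuang_equivariant}}]\label{thm:valuative}
Let $X$ be a Fano variety with an action of a torus. Suppose that $\beta(v) \geq 0$ for every invariant divisorial valuation $v$, with equality only if $v$ is proportional to the valuation induced by a $1$-parameter subgroup of the torus. Then $X$ is K-polystable.
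\end{theorem}

Indeed, K-polystability can be tested on equivariant special test configurations \cite{LWX, Zhuang_equivariant}. Each non-trivial one is determined by an invariant divisorial valuation $v$, and its Futaki invariant is a positive multiple of $\beta(v)$ \cite[\S5]{Fujita}.

K-polystability is preserved by products \cite{Zhuang_product}, and by quotients by finite groups which act freely in codimension $1$ \cite{LZ}. A K-polystable Fano variety with finite automorphism group is K-stable.

\subsection{Toric varieties}

Let $Q \subset N_\RR$ be a lattice polygon with vertices $w_0, \dots, w_m = w_0$ in anticlockwise order. Its \emph{edges} are the vectors $e_i = w_i - w_{i-1}$. Let $U_Q$ be the Gorenstein affine toric $3$-fold associated to the cone over $Q \times \{1\}$. If all $e_i$ are primitive, then $U_Q$ is smooth away from its torus fixed point.

\begin{theorem}[{Altmann \cite{Altmann}; see also \cite[\S4]{Pet_toric}}]\label{thm:altmann}
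Assume that all $e_i$ are primitive. The hull of the deformation functor of $U_Q$ is the quotient of $\CC[\![t_1, \dots, t_m]\!]$ by the ideal generated by $t_1$ and by the sums $\sum_i \langle u, e_i \rangle t_i^k$ for $u \in M$ and $k \geq 1$.
\end{theorem}

We also use that $\rH^1(X,T_X) = 0$ for every toric Fano variety $X$ (\cite[Proof of Theorem~5.1]{Totaro}, \cite[Lemma~4.4]{Pet_survey}).

\section{A versal family of Fano $3$-folds with projective base}\label{sec:family}

Let $Q$ be a lattice polygon with set of edges $E = \{e_1, \dots, e_m\}$, and put
\[
h(u) = -\min_{w \in Q} \langle u, w \rangle \qquad \text{for } u \in M_\RR.
\]
In this section we assume that $Q$ is \emph{admissible}, by which we mean:
\begin{enumerate}[label=(A\arabic*)]
\item every edge is primitive and no vertex lies in $2N$;
\item $h(u) \geq 7$ for every $u \in M \setminus \{0\}$;
\item the subgroup of $\GL(N)$ which preserves $Q$ is $\mu_3$.
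\end{enumerate}

Let $Z \subset (\PP^1)^E$ be the closed subscheme of configurations $p = (p_e)_{e \in E}$ such that
\begin{equation}\label{eq:Z}
\sum_{e \in E} \langle u, e \rangle \, [p_e] = 0 \qquad \text{for all } u \in M,
\end{equation}
as an equality of relative Cartier divisors on $\PP^1$. We also write $p_i$ for $p_{e_i}$. By Newton's identities, the equations of $Z \cap \AA^m$ are $\sum_i \langle u, e_i \rangle p_i^k = 0$ for $k \geq 1$. The group $G = \PGL_2 \times \mu_3$ acts on $Z$ by $((g,\gamma)p)_{\gamma e} = g(p_e)$.

For a closed point $p$, condition \eqref{eq:Z} says that for each $q \in \PP^1$ the edges $e$ with $p_e = q$ add up to zero. They are therefore the edges of a polygon $Q_q$, possibly a segment or a point, which is well defined up to translation. Set $h_q(u) = -\min_{w \in Q_q} \langle u, w \rangle$.

Let $\nu$ be the probability measure on $M_\RR$ with density proportional to $\max(2-h,0)$. It is $\mu_3$-invariant, so linear functions have integral zero. We say that $p$ is \emph{stable} if
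\begin{equation}\label{eq:stable}
\int h_q \, d\nu < \frac12 \int h \, d\nu \qquad \text{for all } q \in \PP^1.
\end{equation}

\begin{theorem}\label{thm:family}
There is a $\QQ$-Gorenstein family $\cX \to Z$ of Fano $3$-folds $X_p$ of constant volume, with a fibrewise faithful action of $T$, such that:
\begin{enumerate}[label=(\roman*)]
\item isomorphisms $X_p \to X_{p'}$ modulo $T$ correspond bijectively to the elements of $G$ which take $p$ to $p'$;
\item the classifying morphism $Z \to \cF$ is smooth;
\item if $p$ is stable, then $X_p$ is K-polystable.
\end{enumerate}
\end{theorem}

\subsection{Definition and first properties of $\cX$}\label{sec:definition}

Consider the $N$-valued divisors
\[
\bw_k = [p_1] \otimes w_0 + \sum_{i=1}^k [p_i] \otimes e_i
\]
on $\PP^1 \times Z$. The degree of $\bw_k$ is $w_k$, and $\bw_m = \bw_0$ by \eqref{eq:Z}. For $u \in M$, choose a vertex $w_k$ at which $u$ is minimal and set
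\[
D_u = -\langle u, \bw_k \rangle.
\]
Any vertex $w_l$ can be reached from $w_k$ by a path in $\partial Q$ along which $u$ does not decrease. Thus $D_u + \langle u, \bw_l \rangle$ is a non-negative combination of the $[p_i]$. It follows that $D_u$ does not depend on the choice of $k$, and that $D_u + D_{u'} - D_{u+u'}$ is effective. The degree of $D_u$ is $h(u)$. At a closed point, $D_u = \sum_q h_q(u)[q]$, provided that each $Q_q$ is suitably translated; then $\sum_q Q_q = Q$.

We define $\cX = \Proj_Z R$, where
\[
R = \bigoplus_{d \geq 0} R_d, \qquad R_d = \bigoplus_{u \in M} \mathrm{pr}_{Z*} \big( \cO(d)(-D_u) \big) \chi^u.
\]
The $M$-grading gives the action of $T$.

Let $z_0, z_1$ be homogeneous coordinates on $\PP^1$. Locally on $Z$, choose linear forms $\ell_i$ cutting out $[p_i]$, and let $y_u$ be the product of $\chi^u$ with an equation of $D_u$. Then
\[
R = \bigoplus_{u \in M} \cO_Z[z_0,z_1] \, y_u, \qquad \deg y_u = h(u).
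\]
Up to a unit of $\cO_Z$, the ratio $y_u y_{u'}/y_{u+u'}$ is a monomial in the $\ell_i$. This monomial is $1$ when $u$ and $u'$ lie in the same cone of the normal fan of $Q$. Hence $R$ is finitely generated, and $\cX \to Z$ is flat and projective with integral fibres. Moreover $\cX$ is covered by the open set $\cX^\circ = \{(z_0,z_1) \neq 0\}$ and by the charts $\{y_u \neq 0\}$, where $u$ is the primitive inner normal of an edge.

\subsection*{The charts of the edges}
Let $u$ be the primitive inner normal of $e_i$. Pick $u' \in M$ with $\langle u', e_i \rangle = 1$ and an integer $k \gg 0$. Set $y = y_{ku+u'}$ and $y' = y_{ku-u'}/y_u^{2k}$. After rescaling $\ell_i$, we have
\begin{equation}\label{eq:chart}
R[y_u^{-1}] = \cO_Z[z_0,z_1,y,y',y_u^{\pm 1}]/(yy' - \ell_i).
\end{equation}
Therefore, locally on $Z$, the chart $\{y_u \neq 0\}$ is a trivial family with fibre $\AA^3/\mu_{h(u)}$. The weights are $(a,1-a,1)$, where $a = \deg y$.

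By (A1), $w_{i-1}$ and $w_i$ are distinct and non-zero modulo $2$, so $h(u) = |\det(w_{i-1},w_i)|$ is odd. The group $\mu_{h(u)}$ acts freely in codimension $1$. It acts on the volume form with weight $2$, hence faithfully. Thus the canonical cover of each fibre of this chart is smooth. We also see from \eqref{eq:chart} that $X_p \setminus X_p^\circ$ has codimension $2$.

\subsection*{The open set $X_p^\circ$}
The map $\pi = [z_0:z_1] \colon X_p^\circ \to \PP^1$ is the relative spectrum of $\bigoplus_u \cO(-D_u)\chi^u$. Let $z$ be an affine coordinate on $\PP^1$ which vanishes at $q$. Over a neighbourhood of $q$, the variety $X_p^\circ$ coincides with
\[
\Spec \bigoplus_{u \in M} \CC[z] \, z^{h_q(u)} \chi^u,
\]
the Gorenstein toric variety of the cone over $Q_q \times \{1\}$. On it, the divisor of $z$ is the reduced toric boundary. If $\eta$ is an invariant volume form on $T$, then $dz \wedge \eta$ generates the canonical sheaf. We obtain an isomorphism
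\begin{equation}\label{eq:canonical}
\pi^* \omega_{\PP^1} \simeq \omega_{X_p^\circ}, \qquad dz \mapsto dz \wedge \eta.
\end{equation}

These descriptions show that $X_p$ is klt and that $\cX \to Z$ is $\QQ$-Gorenstein. By \eqref{eq:canonical}, $-K_{X_p}$ is the ample class $\cO(2)$ and
\begin{equation}\label{eq:sections}
\rH^0(X_p, -kK_{X_p}) = \bigoplus_{u \in M} \rH^0\big(\PP^1, T_{\PP^1}^{\otimes k}(-D_u)\big) \chi^u.
\end{equation}
In particular, $X_p$ is a Fano $3$-fold whose volume is independent of $p$. By (A2), only $u=0$ contributes to \eqref{eq:sections} when $k \leq 3$.

\subsection{Isomorphisms --- proof of Theorem~\ref{thm:family}(i)}\label{sec:isomorphisms}

Let $(g,\gamma) \in G$, let $p$ be the universal point of $Z$, and let $p' = (g,\gamma)p$. If $\gamma w_k = w_{k'}$, the difference $(g \otimes \gamma)\bw_k(p) - \bw_{k'}(p')$ has degree $0$ and does not depend on $k$. Locally on $Z$, there are therefore rational functions $f_u$ on $\PP^1 \times Z$, multiplicative in $u$, such that
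\begin{equation}\label{eq:compare}
D_{\gamma^* u}(p) = g^* D_u(p') + \divi f_u.
\end{equation}
The formulae
\begin{equation}\label{eq:lift}
z \mapsto g(z), \qquad \chi^u \mapsto f_u \chi^{\gamma^* u}
\end{equation}
then define, locally on $Z$, an isomorphism from $\cX$ to $(g,\gamma)^*\cX$. For $\gamma = 1$ we can take $f_u=1$, so the family $\cX \to Z$ is $\PGL_2$-equivariant.

Conversely, let $\varphi \colon X_p \to X_{p'}$ be an isomorphism of closed fibres. By \eqref{eq:sections}, $X_p$ is the $\Proj$ of its anticanonical ring, and the degree $1$ part of this ring is $\rH^0(\PP^1, T_{\PP^1})$. Hence $\varphi$ maps $X_p^\circ$ to $X_{p'}^\circ$ and covers some $g \in \PGL_2$.

The generic fibre of $\pi$ is $\Spec \CC(z)[M]$. Looking at units, we see that $\varphi$ has the form \eqref{eq:lift} for some $\gamma \in \GL(N)$, and that \eqref{eq:compare} holds. Taking degrees in \eqref{eq:compare} gives $\gamma Q = Q$, so $\gamma \in \mu_3$. Taking the coefficient of $[q]$ shows that the polygon of $p'$ at $g(q)$ is a translate of $\gamma Q_q$. This means that $p' = (g,\gamma)p$. Finally, \eqref{eq:compare} determines each $f_u$ up to a constant, so $(g,\gamma)$ determines $\varphi$ up to $T$. \qed

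\subsection{Versality --- proof of Theorem~\ref{thm:family}(ii)}

Let $0 \in Z$ be the configuration with all $p_i = 0$, and let $B = Z \cap \AA^m \cap \{p_1 = 0\}$. The fibre $X_0$ is toric. Its open subset $X_0^\circ$ is the union of $U_Q = \pi^{-1}(\AA^1)$ and of a smooth chart.

\begin{lemma}\label{lem:KS}
The deformation of $U_Q$ induced by $\cX|_B$ has injective Kodaira--Spencer map.
\end{lemma}

\begin{proof}
Take a tangent vector $p_i = \epsi c_i$ of $B$, where $\epsi^2=0$ and $c_1=0$. The corresponding deformation of $\cO(U_Q)$ is the algebra $R' = \bigoplus_u \CC[\epsi][z] \, y_u$, with $\ell_i = z - \epsi c_i$. It is graded by $M \oplus \ZZ$, with $y_u$ in degree $(u,h(u))$ and $z, \epsi$ in degree $(0,1)$.

Suppose that $R' \to \cO(U_Q)$ has a section $s$ as a map of $\CC$-algebras. The homogeneous components of $s$ of non-zero degree take values in the square-zero ideal $\epsi R'$. Hence the component of degree zero is again a multiplicative section, and we may assume that $s$ is graded. Then $s(y_u) = y_u$ for all $u$, and $s(z) = z - \epsi c$ for some $c \in \CC$. In the notation of \eqref{eq:chart}, we have in $R'$
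\[
y_{ku+u'} \, y_{ku-u'} = (z - \epsi c_i) \, y_{2ku}.
\]
Applying $s$ to the reduction of this equation gives $c_i = c$ for every $i$. Since $c_1 = 0$, the tangent vector is zero.
\end{proof}

Let $H_U$ be the hull of the deformation functor of $U_Q$, and let $H_X$ be the hull of $\DefqG X_0$. Restriction to $U_Q$ and the family $\cX|_B$ give local homomorphisms
\[
H_U \longrightarrow H_X \longrightarrow \widehat{\cO}_{B,0}.
\]
The composite is surjective by Lemma~\ref{lem:KS}. Its source and target are isomorphic noetherian rings by Theorem~\ref{thm:altmann}, so it is an isomorphism. By \S\ref{sec:definition}, the sheaf $\mathscr{T}^{\mathrm{qG},1}_{X_0}$ is supported at the fixed point of $U_Q$. Since $\rH^1(X_0,T_{X_0}) = 0$, the sequence \eqref{eq:localglobal} shows that $H_U \to H_X$ is surjective. Therefore both arrows are isomorphisms, and $B \to \cF$ is smooth at $0$.

Translations identify $Z \cap \AA^m$ with $B \times \AA^1$, and $\cX$ with the pullback of $\cX|_B$. Thus $Z \to \cF$ is smooth at $0$. Its smooth locus is open and $\PGL_2$-invariant, and $0$ lies in the closure of every $\PGL_2$-orbit. Hence $Z \to \cF$ is smooth everywhere. \qed

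\subsection{K-polystability --- proof of Theorem~\ref{thm:family}(iii)}

Let $v$ be a $T$-invariant divisorial valuation over $X_p$. There are $q \in \PP^1$, $b \geq 0$ and $\xi \in N_\RR$ such that
\[
v\Big(\sum_u f_u \chi^u\Big) = \min_u \big( b \ord_q f_u + \langle u, \xi \rangle \big) \qquad \text{for } f_u \in \CC(\PP^1).
\]
Choose an affine coordinate $z$ which vanishes at $q$, and let $\Omega = (dz/z) \wedge \eta$. The valuation $v$ is monomial in $z$ and the $\chi^u$, so $\Omega$ has a simple pole along the corresponding divisor. Hence $A_{X_p}(v) = -v(\divi \Omega)$. For a section $s = f \chi^u \Omega^{-k}$ of $-kK_{X_p}$ we get
\[
v(s) - k A_{X_p}(v) = b \ord_q f + \langle u, \xi \rangle.
\]

By \eqref{eq:sections}, $s$ is regular if and only if $\divi f + k[0] + k[\infty] \geq D_u$. If $h(u) \leq 2k$, such functions $f$ form a space of dimension $2k - h(u) + 1$. Their orders at $q$ are the integers from $h_q(u) - k$ to $h_q(u) + k - h(u)$, whose average is $h_q(u) - h(u)/2$. Summing over $u$ and letting $k \to \infty$, we find
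\[
\beta(v) = -\int \Big( b \big(h_q - \tfrac12 h\big) + \langle \, \cdot \, , \xi \rangle \Big) d\nu = b \left( \frac12 \int h \, d\nu - \int h_q \, d\nu \right).
\]
If $p$ is stable, then $\beta(v) \geq 0$, with equality only for $b=0$. In that case $v$ is induced by $\xi$, and Theorem~\ref{thm:valuative} applies. \qed

\section{Connected components of K-stable Fano $3$-folds}\label{sec:quotients}

This section is devoted to the proof of Theorem~\ref{thm:main}. We fix a non-empty pair variety $Y \subseteq (\PP^1)^r$. After a change of coordinate on $\PP^1$, we assume that the three constants allowed in \eqref{eq:pairs} are $1, \zeta, \zeta^2$.

\subsection{Construction of the polygon}

Let $F = \QQ(\zeta)$, $I = \{0,1,\dots,2r\}$ and $A = I \times \ZZ/3\ZZ$. Note that $|A|$ is an odd multiple of $3$. Let $L \subseteq F^I$ be the subspace defined by $f_0 = f_{r+1} = \dots = f_{2r}$ and by one equation
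\[
f_a + f_b = f_c + f_d
\]
for each of the relations \eqref{eq:pairs} which define $Y$. Here $f_a$ stands for $f_i$ if $a = x_i$, and for $\zeta^{-j} f_0$ if $a = \zeta^j$. Set
\[
\Lambda = \big\{ (\zeta^{-j} f_i)_{(i,j) \in A} \mid f \in L \big\} \subseteq F^A.
\]
The coordinates of every vector of $\Lambda$ add up to zero, and every non-zero vector of $\Lambda$ has at least $3$ non-zero coordinates.

\begin{proposition}\label{prop:polygon}
There are vectors $a_\alpha \in N$, for $\alpha \in A$, such that the $\zeta^k a_\alpha$ with $k \in \ZZ/3\ZZ$ are the $3|A|$ edges of an admissible polygon $Q$, and:
\begin{enumerate}
\item for $c \in (\mu_6 \cup \{0\})^A$, we have $\sum_\alpha c_\alpha a_\alpha = 0$ if and only if $c \in \Lambda$;
\item a point $p \in Z$ is stable if each $q \in \PP^1$ equals $p_e$ for fewer than half of the edges $e$.
\end{enumerate}
\end{proposition}

\begin{proof}
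Let $\Phi \subseteq \CC^A$ be the orthogonal of $\Lambda$ for the bilinear form $\sum c_\alpha a_\alpha$. It is defined over $F$ and contains $\mathbf{1} = (1, \dots, 1)$. Let $\Phi^\circ$ be the set of $a \in \Phi$ such that
\[
\textstyle\sum c_\alpha a_\alpha \neq 0, \qquad \operatorname{Im} a_\alpha \neq 0, \qquad \operatorname{Im} (a_\alpha \overline{a_{\alpha'}}) \neq 0
\]
for all $c \in (\mu_6 \cup \{0\})^A \setminus \Lambda$ and all $\alpha \neq \alpha'$. None of these functions vanishes identically on $\Phi$. For the last one, vanishing would force the linear forms $a_\alpha$ and $a_{\alpha'}$ to be proportional on $\Phi$. They would be equal because $\mathbf{1} \in \Phi$, and $\Lambda$ would contain a vector with exactly two non-zero coordinates. Hence $\Phi^\circ$ is a dense open cone in $\Phi$, and each of its points satisfies (1).

Let $\lambda = 3 + \zeta$ and let $a \in \Phi^\circ$ be close to $\lambda \mathbf{1}$. The vectors $\zeta^k a_\alpha$ have distinct arguments, so they are the edges of a unique $\mu_3$-invariant polygon $Q(a)$. The edges $a_\alpha$ are consecutive, and they start from the vertex
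\begin{equation}\label{eq:vertex}
w_0 = \frac{1}{\zeta - 1} \sum_\alpha a_\alpha.
\end{equation}
As $a \to \lambda \mathbf{1}$, the polygon $Q(a)$ tends to the equilateral triangle $\Theta$ with centre $0$ and edges $|A| \zeta^k \lambda$. We claim that (A3) and (2) hold for $a$ close enough to $\lambda \mathbf{1}$.

A finite subgroup of $\GL(N)$ which contains $\mu_3$ preserves the euclidean norm, so it lies in the dihedral group of order $12$. The argument of $\lambda$ is not a multiple of $\pi/6$, so the stabiliser of $\Theta$ in this group is $\mu_3$. The same then holds for $Q(a)$, which is (A3).

For $a$ close to $\lambda \mathbf{1}$, a set $E'$ of edges with sum zero contains equally many vectors $\zeta^k a_\alpha$ for each of the three values of $k$. The polygon with edges $E'$ is therefore close to a translate of $(|E'|/|E|)\Theta$. If this polygon is $Q_q$, then $\int h_q \, d\nu \big/ \int h \, d\nu$ is close to $|E'|/|E|$. There are finitely many possibilities for $E'$, so (2) follows.

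Properties (1), (2) and (A3) are invariant under positive scaling. We have shown that they hold on a non-empty open cone in $\Phi^\circ$. Choose $b \in N^A$ in this cone and write $b_\alpha = b'_\alpha + b''_\alpha \zeta$ with integers $b'_\alpha$ and $b''_\alpha \neq 0$. Set
\[
a = \mathbf{1} + s b,
\]
where $s$ is a large positive multiple of $6 \prod_\alpha b''_\alpha$. Then $a$ lies in the same cone. The polygon $Q = Q(a)$ contains a large disc centred at $0$, so (A2) holds.

It remains to check that $Q$ is a lattice polygon which satisfies (A1). Every prime which divides $s b''_\alpha$ divides $s$, so $a_\alpha = (1 + s b'_\alpha) + s b''_\alpha \zeta$ is primitive. As $\sum a_\alpha$ is divisible by $3$, formula \eqref{eq:vertex} gives $w_0 \in N$. In the field $N/2N$ we have $a_\alpha = 1$ and $\sum a_\alpha = 1$, so $w_0 = \zeta$. The endpoints of the edges $a_\alpha$ thus alternate between the non-zero classes $\zeta$ and $\zeta + 1$. The other vertices are obtained from these by multiplying by powers of $\zeta$.
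\end{proof}

From now on, $\cX \to Z$ is the family associated to this polygon.

\subsection{Symmetric configurations}

Let $Z' \subset Z$ be the closed subscheme where the three edges $\zeta^k a_{(0,0)}$ are placed at the points $\zeta^k$. Then $\PGL_2 \times Z' \to Z$ is an open embedding. Let $\theta \in G$ be the element $(z \mapsto \zeta z, \ \zeta)$. It preserves $Z'$, and we consider its scheme of fixed points
\[
(Z')^\theta = \{ p \in Z' \mid p_{\zeta e} = \zeta p_e \text{ for all } e \in E \}.
\]
A point of this scheme is determined by the positions $p_\alpha$ of the edges $a_\alpha$.

For $x \in Y$, set $x_0 = x_{r+1} = \dots = x_{2r} = 1$ and define
\begin{equation}\label{eq:embedding}
p_{(i,j)} = \zeta^j x_i.
\end{equation}

\begin{lemma}\label{lem:W}
Formula \eqref{eq:embedding} identifies $Y$ with $W_{\mathrm{red}}$ for an open and closed subscheme $W \subseteq (Z')^\theta$. Every point of $W$ is stable.
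\end{lemma}

\begin{proof}
Consider the linear map $\Div(\PP^1) \to F \otimes \Div(\PP^1)$ given by
\[
\delta[q] = [q] + \zeta [\zeta q] + \zeta^2 [\zeta^2 q].
\]
It satisfies $\delta[\zeta q] = \zeta^{-1} \delta[q]$. Let $p \in (\PP^1)^E$ be a $\theta$-fixed configuration with $p_{(0,0)} = 1$. The sum of the edges placed at $q$ is $\sum_\alpha c_\alpha a_\alpha$, where $c_\alpha \in \mu_6 \cup \{0\}$ is the coefficient of $[q]$ in $\delta[p_\alpha]$. By Proposition~\ref{prop:polygon}(1), $p \in Z$ if and only if $(\delta[p_\alpha])_\alpha \in \Lambda \otimes \Div(\PP^1)$. With $x_i = p_{(i,0)}$, this amounts to the equations
\begin{gather*}
\delta[p_{(i,j)}] = \delta[\zeta^j x_i] \ \text{ for } (i,j) \in A, \qquad \delta[x_i] = \delta[1] \ \text{ for } i > r, \\
\delta([a]+[b]) = \delta([c]+[d]) \ \text{ for each relation \eqref{eq:pairs}}.
\end{gather*}

Each equation has the form $\delta D = \delta D'$, with $D$ and $D'$ effective of the same degree $\leq 2$. The divisor $\delta D$ determines the multiplicities of $D$ on a free orbit $\{q, \zeta q, \zeta^2 q\}$ up to a common additive constant. At least one of these multiplicities is zero. Hence $D$ and $D'$ agree on $\CC^*$, and
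\[
D - D' = k([0] - [\infty]) \qquad \text{with } |k| \leq 2.
\]
Each value of $k$ is a closed condition, so $k$ is locally constant on $(Z')^\theta$. Let $W$ be the open and closed subscheme on which $k=0$ for every equation. Its closed points are exactly the configurations \eqref{eq:embedding} with $x \in Y$. Since \eqref{eq:embedding} is a closed embedding of $(\PP^1)^r$, we get $W_{\mathrm{red}} \simeq Y$.

For each $i \in I$ there are nine edges $\zeta^k a_{(i,j)}$, and three are placed at each of $x_i$, $\zeta x_i$, $\zeta^2 x_i$. So a point of $\CC^*$ carries at most a third of all edges, and each of $0$, $\infty$ carries at most a fraction $r/(2r+1)$. Proposition~\ref{prop:polygon}(2) gives stability.
\end{proof}

\subsection{The quotient $3$-folds}

By \S\ref{sec:isomorphisms}, we can cover $W$ by open subschemes $S$ over which $\theta$ lifts to an automorphism $\tau$ of $\cX|_S$ of the form \eqref{eq:lift}. Conjugation by $\tau$ acts on $T$ as $\zeta$. The isogeny $1 - \zeta \colon T \to T$ has degree $3$, and we denote its kernel by $T^\zeta$. As this isogeny is surjective, any two lifts of $\theta$ to a closed fibre $X_p$ are conjugate under $T$.

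\begin{lemma}\label{lem:tau}
We have $\tau^3 = 1$. On each fibre $X_p$, the automorphism $\tau$ has finitely many fixed points, and they all lie in $X_p^\circ$.
\end{lemma}

\begin{proof}
The automorphism $\tau^3$ is a section of $T$ over $S$ which commutes with $\tau$. So it is a section of $T^\zeta$, and it is locally constant. Each irreducible component of $Y$ is defined by equalities among the $x_i$ and the $\zeta^j$. Hence the points at which no $x_i$ is $0$ are dense. At such a point, $\pi^{-1}(0)$ is a free $T$-orbit on which $\tau$ acts as $t \mapsto t_0 \cdot \zeta(t)$. This map has a fixed point, so $\tau^3=1$.

Let $u \neq 0$. Up to scalars, $\tau$ permutes $y_u$, $y_{\zeta^* u}$, $y_{\zeta^{*2} u}$, and their product is a form of positive degree in $z_0, z_1$. Hence a fixed point at which $y_u \neq 0$ belongs to $X_p^\circ$. It follows that all fixed points lie in $X_p^\circ$, over some $q \in \{0, \infty\}$.

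If $Q_q$ is a point, then $\pi^{-1}(q)$ is a free $T$-orbit and contains three fixed points. Otherwise $Q_q$ is $2$-dimensional, because $\zeta Q_q$ is a translate of $Q_q$. Then
\[
h_q(u) + h_q(\zeta^* u) + h_q(\zeta^{*2} u) > 0 \qquad \text{for } u \neq 0.
\]
So if $f$ is a function of weight $u \neq 0$ on $\pi^{-1}(q)$, then $f \cdot \tau^* f \cdot \tau^{*2} f = 0$. Every such $f$ vanishes at a fixed point, so $\pi^{-1}(q)$ contains at most one.
\end{proof}

Let $\overline{\cX} \to S$ be the quotient of $\cX|_S$ by $\tau$. Its fibres $\overline{X}_p = X_p/\langle \tau \rangle$ are Fano $3$-folds, all of the same volume $V$. Up to isomorphism, they do not depend on the choice of $\tau$. The reflexive powers of $\omega_{\overline{\cX}/S}$ are the $\tau$-invariant parts of those of $\omega_{\cX/S}$, so the family is $\QQ$-Gorenstein.

\begin{lemma}\label{lem:Kstable}
The $3$-folds $\overline{X}_p$, for $p \in W$, are pairwise non-isomorphic. They are K-stable, with $\Aut(\overline{X}_p) = T^\zeta$.
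\end{lemma}

\begin{proof}
Multiplication by $\zeta$ has determinant $1$ on $N$, so \eqref{eq:canonical} is $\tau$-equivariant. By \eqref{eq:sections}, for $k \leq 3$ the sections of $-kK_{\overline{X}_p}$ are the sections of $T_{\PP^1}^{\otimes k}$ invariant under $z \mapsto \zeta z$. Thus $\rH^0(-K_{\overline{X}_p})$ is spanned by $s = z \partial_z$, and
\[
s^{-3} \cdot \rH^0(-3K_{\overline{X}_p}) = \operatorname{span}(z^{-3}, 1, z^3) \subset \CC(\overline{X}_p).
\]
This subspace is intrinsic to $\overline{X}_p$. It generates the field $\CC(z^3)$, and its poles single out the places $z^3 = 0, \infty$. Hence an isomorphism $\overline{X}_p \to \overline{X}_{p'}$ pulls $z^3$ back to a multiple of $z^{\pm 3}$. Since $X_p$ is the normalisation of $\overline{X}_p$ in $\CC(\overline{X}_p)(z)$, the isomorphism lifts to $X_p \to X_{p'}$.

By Theorem~\ref{thm:family}(i), $p' \in Gp$. As $\theta$ fixes $p$, we get $p' \in \PGL_2 \cdot p$. Both points lie in $Z'$, so $p' = p$. The same theorem gives $\Aut(X_p) = T \rtimes \langle \tau \rangle$. The normaliser of $\langle \tau \rangle$ in this group is $T^\zeta \times \langle \tau \rangle$, so $\Aut(\overline{X}_p) = T^\zeta$.

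By Lemma~\ref{lem:W} and Theorem~\ref{thm:family}(iii), $X_p$ is K-polystable. By Lemma~\ref{lem:tau}, so is $\overline{X}_p$. Its automorphism group is finite, so it is K-stable.
\end{proof}

\begin{lemma}\label{lem:universal}
The family $\overline{\cX} \to S$ is a miniversal $\QQ$-Gorenstein deformation at every closed point $p \in S$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:family}(ii) and $\PGL_2$-equivariance, $Z' \to \cF$ is smooth. The action of $T$ factors it through a smooth representable morphism $Z' \times \mathrm{B}T \to \cF$. This morphism has finite fibres by Theorem~\ref{thm:family}(i), so it is \'etale. Therefore the completion of $Z'$ at $p$ prorepresents $\DefqG X_p$. Moreover, the automorphisms of a deformation over an Artin ring $\Gamma$ which are the identity on $X_p$ form the $\QQ$-vector space $\ker(T(\Gamma) \to T(\CC))$.

Since \eqref{eq:lift} is defined on a neighbourhood of $p$ in $Z$, the action of $\langle \tau \rangle$ on $\DefqG X_p$ is that of $\langle \theta \rangle$ on $Z'$. A deformation is fixed by this action exactly when $\tau$ extends to it. In that case, the extensions of the powers of $\tau$ form an extension of $\ZZ/3\ZZ$ by a $\QQ$-vector space. It splits, uniquely up to conjugation. So the completion of $S$ at $p$ prorepresents the $\langle \tau \rangle$-equivariant $\QQ$-Gorenstein deformations of $X_p$.

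To compare these with the deformations of $\overline{X}_p$, we argue as in \cite{Schlessinger}. Let $j \colon U \hookrightarrow X_p$ be the complement of the fixed points. A deformation of $\overline{X}_p$ restricts to $U/\langle \tau \rangle$, and lifts uniquely to an equivariant deformation $U_\Gamma$ of the \'etale cover $U$. As $X_p$ is Cohen--Macaulay of dimension $3$, we have $j_* \cO_U = \cO_{X_p}$ and $R^1 j_* \cO_U = 0$. Hence $j_* \cO_{U_\Gamma}$ is a flat equivariant deformation of $\cO_{X_p}$. Its sheaf of invariants is the deformation we started from, so this construction is inverse to taking the quotient.

Finally, $X_p$ is Gorenstein near the fixed points, so there the $\QQ$-Gorenstein condition is automatic on both sides. Elsewhere the quotient map is \'etale, and the two conditions are equivalent.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $n=3$. The group $T^\zeta$ acts on $\overline{\cX}$ over $S$. By Lemmas~\ref{lem:Kstable}, \ref{lem:universal} and~\ref{lem:etale}, each morphism $S \to \modspace{3}{V}$ is \'etale. These morphisms agree on closed points, so their reductions glue to an \'etale morphism
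\[
Y \simeq W_{\mathrm{red}} \longrightarrow (\modspace{3}{V})_{\mathrm{red}}, \qquad p \mapsto [\overline{X}_p].
\]
It is injective by Lemma~\ref{lem:Kstable}, so it is an open embedding. Its image is closed because $Y$ is projective. We take for $C$ the open subscheme of $\modspace{3}{V}$ with this support.

For $n \geq 4$, consider the K-polystable Fano $n$-folds $\overline{X}_p \times \PP^{n-3}$. By \cite[Proposition~4.1]{KP}, the map $\DefqG \overline{X}_p \to \DefqG (\overline{X}_p \times \PP^{n-3})$ is formally smooth and bijective on tangent spaces. So $\overline{\cX} \times \PP^{n-3} \to S$ is miniversal at every closed point.

The identity component of $\Aut(\overline{X}_p \times \PP^{n-3})$ is $\PGL_{n-2}$, whose orbits are the fibres of the first projection. Hence an isomorphism between two of our products descends to the first factors. It is a product of isomorphisms, because every morphism from $\overline{X}_p$ to $\PGL_{n-2}$ is constant. Thus the products are pairwise non-isomorphic and their automorphisms extend over $S$. We conclude as for $n=3$. \qed

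\begin{remark}\label{rmk:nilpotents}
The proof shows that $C$ is locally isomorphic to the explicit scheme $W$. If $r \geq 1$, this scheme is nowhere reduced. Indeed, at least six edges stay at the point $1$ along all of $Y$. A linear relation among those other than $a_{(0,0)}$ gives, at every point, a tangent vector to $W$ which is not tangent to $Y$.
\end{remark}

\section{The topology of pair varieties}\label{sec:topology}

In this section, we deduce Theorems~\ref{thm:global} and~\ref{thm:local} from Theorem~\ref{thm:main}. Let $\Delta$ be a finite connected simplicial complex and let $P$ be the poset of its non-empty faces. By barycentric subdivision, $|\Delta|$ is the space of probability measures on $P$ whose support is a chain. For a chain $c \subseteq P$, we denote by $|c|$ the simplex of measures supported on $c$.

\begin{lemma}\label{lem:pi1}
Let $Y$ be a compact polyhedron covered by subpolyhedra $Y_c$, indexed by the chains of $P$, with $Y_\emptyset = \emptyset$ and $Y_c \cap Y_{c'} = Y_{c \cap c'}$. Assume that $Y_c$ is connected for $c \neq \emptyset$, and simply connected for $c$ maximal. Let $\iota \colon |\Delta| \to Y$ be a continuous map with $\iota(|c|) \subseteq Y_c$ which has a continuous left inverse. Then $Y$ is connected and $\iota$ induces an isomorphism of fundamental groups.
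\end{lemma}

\begin{proof}
Connectedness and injectivity are clear. Up to homotopy, a loop in $Y$ is a concatenation of paths $\gamma_j$ in $Y_{c_j}$, with $c_j$ maximal. The common endpoint of $\gamma_j$ and $\gamma_{j+1}$ can be moved, inside $Y_{c_j \cap c_{j+1}}$, to the image of a vertex of $|c_j \cap c_{j+1}|$. Each $\gamma_j$ is then homotopic, relative to its endpoints, to a path in $\iota(|c_j|)$.
\end{proof}

\subsection{Connected components --- proof of Theorem~\ref{thm:global}}

An \emph{upper set} is a subset $U \subseteq P$ which contains $P_{\geq \sigma}$ whenever it contains $\sigma$. Introduce one coordinate $x_U$ for each upper set $U \neq \emptyset, P$, and set $x_\emptyset = 0$ and $x_P = \infty$. Let $Y$ be the pair variety defined by
\begin{equation}\label{eq:modular}
\{x_U, x_{U'}\} = \{x_{U \cap U'}, x_{U \cup U'}\} \qquad \text{for all upper sets } U, U'.
\end{equation}

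For a non-empty chain $c$, let $Y_c$ be the set of $x$ such that $x_U$ depends only on $U \cap c$. The sets $U \cap c$ are the final segments of $c$, which are nested. Hence $Y_c \subseteq Y$ and $Y_c \simeq (\PP^1)^{\# c - 1}$.

We claim that the $Y_c$ cover $Y$ and that $Y_c \cap Y_{c'} = Y_{c \cap c'}$. For $x \in Y$ and $\sigma \in P$, set $D_\sigma = [x_{P_{\geq \sigma}}] - [x_{P_{> \sigma}}]$. If $U$ and $U \sqcup \{\sigma\}$ are upper sets, then \eqref{eq:modular} with $U' = P_{\geq \sigma}$ gives $[x_{U \cup \{\sigma\}}] - [x_U] = D_\sigma$. By induction,
\[
[x_U] = [0] + \sum_{\sigma \in U} D_\sigma.
\]
So $x \in Y_c$ if and only if $c$ contains the non-empty set $\{\sigma \mid D_\sigma \neq 0\}$, and it remains to see that this set is a chain. Let $\sigma, \sigma'$ be incomparable and let $U = P_{> \sigma} \cup P_{> \sigma'}$. Then
\[
D_\sigma = [x_{U \cup \{\sigma\}}] - [x_U] = [x_{U \cup \{\sigma, \sigma'\}}] - [x_{U \cup \{\sigma'\}}].
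\]
If $D_\sigma \neq 0$, this forces $x_U = x_{U \cup \{\sigma'\}}$, that is $D_{\sigma'} = 0$. The claim follows.

Let $\psi \colon \PP^1 \to [0,1]$ be the map $z \mapsto |z|/(1+|z|)$, which restricts to a homeomorphism on the real interval $[0,\infty]$. Define $\iota \colon |\Delta| \to Y$ by sending a measure $\kappa$ to the point with $x_U \in [0,\infty]$ and $\psi(x_U) = \kappa(U)$. Then $\iota(|c|) \subseteq Y_c$.

In the other direction, for $x \in Y$ set
\[
\phi_x(U) = \max_{U' \subseteq U} \psi(x_{U'}), \qquad \rho(x)(\sigma) = \phi_x(P_{\geq \sigma}) - \phi_x(P_{> \sigma}),
\]
where $U'$ runs over upper sets. If $x \in Y_c$, then $\phi_x(U)$ depends only on $U \cap c$, and it increases from $0$ to $1$ as $U \cap c$ grows. So $\rho(x) \in |c|$. The map $\rho \colon Y \to |\Delta|$ is continuous, and $\rho \circ \iota$ is the identity.

By Lemma~\ref{lem:pi1}, $Y$ is connected and $\iota$ induces an isomorphism of fundamental groups. Theorem~\ref{thm:main} provides a connected component $C$ homeomorphic to $Y$. The last assertion holds because every finitely presented group is the fundamental group of a finite simplicial complex. \qed

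\subsection{Singularities --- proof of Theorem~\ref{thm:local}}

Take coordinates $t_1, \dots, t_r$, and one further coordinate $s_{ij}$ for each generator $t_i t_j$ of $J$. Let $Y$ be the pair variety defined by the relations $\{t_i, t_j\} = \{0, s_{ij}\}$. On the open set where all coordinates are finite, they read $t_i t_j = 0$ and $s_{ij} = t_i + t_j$. Since $J$ is radical, this open set is isomorphic to $\Spec \CC[t_1, \dots, t_r]/J$. Theorem~\ref{thm:main} gives (1).

For (2), choose $\Delta$ of positive dimension with the given fundamental group. Apply (1) to the ideal $J \subset \CC[t_\sigma \mid \sigma \in P]$ generated by the products $t_\sigma t_{\sigma'}$ with $\sigma, \sigma'$ incomparable. The link of the origin is
\[
\Big\{ t \in \CC^P \ \Big| \ \textstyle\sum_\sigma |t_\sigma| = 1 \text{ and the support of } t \text{ is a chain} \Big\}.
\]
The points supported on a non-empty chain $c$ form a sphere of dimension $2 \# c - 1$. It is connected, and it is simply connected for $c$ maximal because then $\# c \geq 2$. The link contains $|\Delta|$, and $(t_\sigma) \mapsto (|t_\sigma|)$ is a retraction. By Lemma~\ref{lem:pi1}, its fundamental group is $\pi_1(|\Delta|)$. \qed

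\end{document}
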